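# A Near-Linear-Time Approximation Scheme for T-Joins and Metric Perfect Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a $(1+\varepsilon)$-approximate minimum-weight $T$-join in an arbitrary nonnegatively weighted graph with $m$ edges in randomized time $2^{O(1/\varepsilon)}\,m\log^{O(1)}m$. To our knowledge, the best ratio previously known in near-linear time was the factor 2 of Goemans and Williamson. The result gives near-linear-time approximation schemes for minimum-cost perfect matching in general metrics and for the Chinese postman problem. It also gives a near-linear-time $(3/2+\varepsilon)$-approximation for metric TSP on sparse graphs.

## 1. Introduction

Let $G=(V,E)$ be a connected graph with $n$ vertices, $m$ edges and weights $w\ge0$, and let $T\subseteq V$ have even size. A *$T$-join* is an edge set whose odd-degree vertices are exactly $T$. Its minimum weight, OPT, equals the minimum cost of a perfect matching of $T$ in the shortest-path metric [EJ]. We ask whether this problem has a near-linear-time approximation scheme.

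### Previous results

- **Exact or $(1+\varepsilon)$-approximate solutions.** The scaling algorithms of Gabow and Tarjan [GT] and Duan, Pettie and Su [DPS] give time $\tilde O(m^{3/2})$ or $\tilde O(|T|m+|T|^{5/2})$. For an explicit $n$-point metric they give $\tilde O(n^{5/2})$.
- **Near-linear time.** The 2-approximation of Goemans and Williamson [GW] runs in $O(n^2)$ time on explicit metrics [GP]. On graphs it runs in $O(m\log^2n)$ time with ratio $2+o(1)$ [CHLP]. It is still the near-linear-time matching routine in current work on TSP [EGPV].
- **Special cases.** Near-linear-time schemes are known in the Euclidean plane [VA] and for the bipartite analogue, transshipment [ASZ, Li].
- **Maximum matching.** Duan and Pettie [DP] approximate *maximum*-weight matching in linear time. A recent preprint [OAI] reports almost-linear time for maximum-*cardinality* matching. The standard reductions from our problem do not preserve these guarantees. Complementing the weights destroys the relative error, and removing weights costs a factor of the largest integer weight [Pet].

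### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$, a randomized algorithm running in time $2^{O(1/\varepsilon)}\,m\log^{O(1)}m$ returns, with high probability, a $T$-join of weight at most $(1+\varepsilon)\mathrm{OPT}$.

The exponent of the logarithm does not depend on $\varepsilon$. Taking $\varepsilon=1/\log\log m$ gives ratio $1+o(1)$ in time $m\log^{O(1)}m$. The constants are large, and we do not obtain polynomial dependence on $1/\varepsilon$.

**Corollary 2.** Within the same time one can compute:

1. a $(1+\varepsilon)$-approximate minimum-cost perfect matching of $T$ in the metric of $G$, which takes $\tilde O(n^2)$ time for an explicit metric and fixed $\varepsilon$;
2. a Chinese postman tour whose excess over $w(E)$ is at most $1+\varepsilon$ times the optimal excess;
3. a TSP tour of cost at most $3/2+\varepsilon$ times the Held–Karp bound.

*Proof.* For (1), remove cycles from the join and split the resulting forest into edge-disjoint paths that pair up $T$. For (2), let $T$ be the odd-degree vertices of $G$ [EJ]. For (3), let $T$ be the odd-degree vertices of a minimum spanning tree, as in Christofides' algorithm. The tree costs at most the Held–Karp bound, and the optimal join at most half of it [Wol]. ∎

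For fixed $\varepsilon$, item (3) removes the $n^{3/2}$ term from the $\tilde O(m/\varepsilon^2+n^{3/2}/\varepsilon^3)$ bound of Chekuri and Quanrud [CQ].

### Approach

Like [CQ], we run the matching algorithm only on a randomly sparsified instance, and use the $T$-join linear program to certify that little was lost. They sparsify once and compare the join with the Held–Karp bound, which can exceed OPT by any factor.

We sparsify at each of a sequence of distance scales, using a different sampler, and compare with OPT itself. At scale $\mu$ we have a partial join and a set $Q$ of vertices with the wrong parity. Residual costs may be negative, but every residual path costs at least $-2\mu$. We sample a sparse graph on $Q$, solve a matching problem with penalties on it, and lift both the primal and the dual solution to $G$. This advances the scale by a factor $2^{\Theta(1/\varepsilon)}$ at an additive loss of $O(\mu|Q|)$. Choosing the scales adaptively makes these losses sum to $O(\varepsilon)\mathrm{OPT}$.

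## 2. Preliminaries

Replacing each vertex by a path of zero-weight edges, with one copy inheriting membership in $T$, we assume that $G$ has maximum degree 3. From now on $n=O(m)$ is the number of its vertices, and $G$ need not be connected. The notation $\tilde O$ hides factors polynomial in $\log n$ and in the bit length of the numbers, which is bounded in Section 4.

Write $\oplus$ for symmetric difference, $\partial P$ for the odd-degree vertices of an edge set $P$, and $\delta(S)$ for the edges leaving $S$. Note that $|\delta(S)\cap P|\equiv|S\cap\partial P|\pmod 2$.

For $c:E\to\mathbb R$, let $c^F$ be $c$ with its signs reversed on $F$. If $N$ is the set of negative edges of $c$, then

$$c^F(P)=c(F\oplus P)-c(F),\qquad c(P)=|c|(N\oplus P)-|c|(N).\tag{1}$$

A *moat system* $y$ assigns positive values $y_S$ to a laminar family of vertex sets. Put $y(e)=\sum_{S:\,e\in\delta(S)}y_S$. The *width* of $y$ is $\max_v\sum_{S\ni v}y_S$. We call $y$ a *certificate* for $c$ if

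- $y(e)\le|c(e)|$ for every edge, with equality on negative edges, and
- $\delta(S)$ contains at most one negative edge, for every $S$ in the family.

**Lemma 3.** If $c$ has a certificate of width at most $\mu$, then $c(P)\ge-\mu|\partial P|$ for all $P\subseteq E$.

*Proof.* We have $c(P)\ge\sum_Sy_S\big(|\delta(S)\cap P|-2|\delta(S)\cap P\cap N|\big)$. The bracket is nonnegative unless $|\delta(S)\cap P|=1$. In that case it is at least $-1$, and $S$ meets $\partial P$. ∎

In particular, such a $c$ is *conservative*: it has no negative cycle. For conservative costs, the *distance* $d(u,v)$ is the minimum cost of a simple $u$–$v$ path. Equivalently, it is the minimum of $c(P)$ over sets with $\partial P=\{u\}\oplus\{v\}$.

The next lemma is proved in Section 5.

**Lemma 4 (shortest paths).** Suppose $c$ is given with a certificate of width at most $\mu$. Let $\tau>0$, and let $d$ be the distance for the costs $c(e)+\tau$. Given offsets $o:V\to\mathbb R$, one can compute in $\tilde O(n)$ time, for all $v$,

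$$\pi(v)=\min_u\big(o(u)+d(u,v)\big)$$

and the first minimizer $\sigma(v)$ in a fixed vertex order. Afterwards, a shortest $\sigma(v)$–$v$ path can be listed in time $\tilde O\big(1+(d(\sigma(v),v)+2\mu)/\tau\big)$.

A vertex is excluded as a source by giving it a sufficiently large ("huge") offset.

For values $z_B$ on a laminar family, write $z(u,v)=\sum_{B\ni u,v}z_B$.

**Fact A (Duan–Pettie [DP]).** Given a graph of size $k$, edge profits $p$ and $\gamma\in(0,1)$, one can compute in $\tilde O(k/\gamma)$ time a matching $M$, vertex values $a\ge0$, and values $z\ge0$ on a laminar family of odd sets, such that

$$a_u+a_v+z(u,v)\ge p(uv)\ \text{ for every edge},\qquad \sum_va_v+\sum_Bz_B\frac{|B|-1}2\le(1+\gamma)p(M).$$

These are the final duals of their scaling algorithm, rescaled. Those duals vanish on free vertices, dominate every edge up to a factor $1-O(\gamma)$, and are tight on $M$ up to a factor $1+O(\gamma)$. Edges of nonpositive profit can be ignored.

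**Fact B (Sebő [Seb]).** Consider a connected bipartite graph with conservative $\pm1$ costs, and let $f$ be the distance from a vertex $s$. For an integer $i$, let $D$ be a component of the subgraph induced by $\{f\le i\}$. Then $\delta(D)$ contains no negative edge if $s\in D$, and exactly one otherwise.

We need a weighted form. Given $f$, define the *height* of an edge by

$$h(uv)=\tfrac12\big(f(u)+f(v)+|c(uv)|\big).$$

The *level graph* at $t$ consists of the vertices with $f\le t$ and the edges with $h\le t$. An *open end* is a pair $(u,e)$ where $e$ is a negative edge at $u$ and $f(u)\le t<h(e)$.

**Lemma 5.** Let a connected graph have rational conservative costs, and let $f$ be the distance from $s$. Then $h(uv)\ge\max(f(u),f(v))$. In every level graph, the component containing $s$ has no open end, and every other component has exactly one.

*Proof.* Contract the zero edges and delete the resulting loops, which are nonnegative. This changes neither distances, nor level components, nor open ends. Scale the costs to even integers and subdivide every edge into edges of cost $\pm1$. The resulting graph is bipartite.

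A path reaches a point of an original edge $e$ through one of its two ends. Along $e$, therefore, $f$ is the minimum of two linear functions with slopes $+1$ and $-1$, one of which may be infinite. So $f$ rises to $h(e)$ and then falls. Consequently the level components correspond to those of Fact B, and the negative unit edges leaving them correspond to open ends. ∎

## 3. Advancing the scale

Fix an integer $L\ge1$ and put $K=4^L$.

**Proposition 6.** Let $c$ be given with a certificate of width at most $\mu$, where $\mu>0$, and let $\emptyset\ne Q\subseteq V$. Put

$$\eta=\mu|Q|,\qquad \Phi=\min_{P\subseteq E}\big(c(P)+K\mu\,|Q\oplus\partial P|\big).$$

In time $K^{O(1)}\tilde O(n)$, with high probability, one can compute a set $F\subseteq E$, a number $\lambda\in[2^L\mu,K\mu]$, and costs $c'$ with a certificate of width at most $\lambda$, such that

$$\text{(a)}\quad\|c'-c^F\|_1\le50\eta,\qquad\qquad\text{(b)}\quad\lambda\,|Q\oplus\partial F|\le\frac{2\Phi+19\eta}{L}.$$

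The rest of this section proves the proposition.

Choose a power of two $\tau$ with $\eta/2<\tau|E|\le\eta$, and put $\bar c=c+\tau$. Throughout the section, $d$ is the distance for $\bar c$, and $N$ is the set of negative edges of $\bar c$. By Lemma 3,

$$\bar c(P)\ge-\mu|\partial P|,\qquad d(u,v)\ge-2\mu.\tag{2}$$

By the choice of $\tau$, Lemma 4 lists a shortest path of cost at most $K\mu$ in time $\tilde O(Kn/|Q|)$.

### 3.1 Sparsification

For a set $A\subseteq V$ of *sinks*, define

$$r_q=\min\Big(K\mu,\ \min_{v\in A}d(q,v)\Big),\qquad R(v)=\{q\in Q:d(q,v)<r_q\}.$$

We sample sinks where the lists $R(v)$ are long, adapting the center selection of Thorup and Zwick [TZ].

**Lemma 7.** In time $\tilde O(KLn)$, with high probability, one can find $A$ with $|A|\le|Q|/(KL)$ such that every list has size $O(KL\log n)$. The algorithm also finds all $r_q$, all lists, and $d(q,v)$ for every $q\in R(v)$.

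*Proof.* Let $\kappa$ be an integer that is a large constant multiple of $\log n$, and put $b=3\kappa KL$. Let $W=\{v:|R(v)|\ge b\}$.

*Computing the lists for a given $A$.* One call to Lemma 4 gives all $r_q$. Now sample each $q\in Q$ independently with probability $1/b$, and call Lemma 4 with the sampled vertices as sources and offsets $-r_q$. Whenever $\pi(v)<0$, record $\sigma(v)$ and its distance at $v$. Only members of $R(v)$ are recorded.

Order $R(v)$ by $d(q,v)-r_q$, breaking ties by the fixed vertex order. For $i\le b$, the $i$-th element is recorded with probability $b^{-1}(1-1/b)^{i-1}\ge1/(3b)$. So $O(b\log n)$ repetitions identify $W$, and the entire list of every $v\notin W$, with high probability.

*Choosing $A$.* Start with $A=\emptyset$. For up to $\kappa$ rounds, while $W\neq\emptyset$, add $k=\lceil2|Q|/b\rceil$ independent uniform samples from $W$ to $A$. Lists only shrink.

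Fix $q$ and order $W$ by distance from $q$. The $i$-th vertex keeps $q$ in its list only if none of the first $i$ vertices is sampled. The expected number of vertices of $W$ that keep $q$ is thus at most $\sum_i(1-i/|W|)^k\le|W|/k$. Hence the expected size of the new $W$ is at most $|Q||W|/(kb)\le|W|/2$. With high probability, $W$ is empty after $\kappa$ rounds.

A round takes place only if $|Q|\ge b$, and then $k\le3|Q|/b$. So $|A|\le3\kappa|Q|/b=|Q|/(KL)$. ∎

We keep the data structures from these calls so that the corresponding paths can be listed later.

Define a multigraph $\Gamma$ on $Q$, with lengths $\ell$, as follows.

- For each $uv\in E$ and distinct $q\in R(u)$, $q'\in R(v)$, add an edge $qq'$ of length $d(q,u)+|\bar c(uv)|+d(q',v)$.
- For each $q\in Q$ and $q'\in R(q)\setminus\{q\}$, add an edge $qq'$ of length $d(q',q)$.

The graph $\Gamma$ has $\tilde O(K^2L^2n)$ edges, each of length at least $-4\mu$.

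### 3.2 Matching on the sparse graph

For $\lambda\in[2\mu,K\mu]$, put $\rho_q=\min(\lambda,r_q)$. For a matching $M$ of $\Gamma$, let

$$C_\lambda(M)=\ell(M)+\sum_{q\text{ unmatched}}\rho_q,$$

and let $C^*(\lambda)$ be the minimum over all matchings. By (2), $C^*(\lambda)\ge-2\eta$.

Give each edge the profit $p(qq')=\rho_q+\rho_{q'}-\ell(qq')$. Then $C_\lambda(M)=\sum_q\rho_q-p(M)$. Each profit is at most $4\lambda$, so $p(M)\le2K\eta$.

Apply Fact A with $\gamma=1/(2KL)$. Put $Y_q=\rho_q-a_q$ and $Z=\sum_Bz_B(|B|-1)/2$. We obtain

$$Y_q\le\min(\lambda,r_q),\qquad Y_q+Y_{q'}-z(q,q')\le\ell(qq')\ \text{ for every edge of }\Gamma,\tag{3}$$

$$C_\lambda(M)-\eta/L\ \le\ \sum_qY_q-Z\ \le\ C^*(\lambda).\tag{4}$$

The last inequality is weak duality.

### 3.3 Lifting the dual

The following lemma turns the dual on $\Gamma$ into a packing of odd cuts in all of $G$.

**Lemma 8.** In $\tilde O(n)$ time one can compute a moat system $y$ of width at most $\lambda$ such that $y(e)\le|\bar c(e)|$ for every edge, every set in the family meets $\partial N\oplus Q$ in an odd number of vertices, and

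$$\sum_Sy_S\ \ge\ |\bar c|(N)+\sum_qY_q-Z-4\eta.$$

*Proof.* Put $o_q=2\mu-Y_q$. Use Lemma 4 to compute

$$\pi(v)=\min\Big(\min_{u\in V}d(u,v),\ \min_{q\in Q}\big(o_q+d(q,v)\big)\Big).$$

By (2) and (3), $-\lambda\le\pi\le0$.

For the analysis, add a vertex $s$. Join it to every vertex by an edge of cost $\Omega$, and to each $q\in Q$ by a second edge of cost $\Omega+o_q$. For large $\Omega$ the new edges are positive, the costs remain conservative, and the distance from $s$ is $\Omega+\pi$. Apply Lemma 5 and subtract $\Omega$ from all levels. The height of an edge of $G$ and the height of the second edge $sq$ are, respectively,

$$h(uv)=\tfrac12\big(\pi(u)+\pi(v)+|\bar c(uv)|\big),\qquad \theta_q=\tfrac12\big(o_q+\pi(q)\big)\ge\pi(q).$$

Let $G_t$ be the level graph at $t$ with $s$ removed, and let $Q_t=\{q\in Q:\theta_q\le t\}$.

For each set $S$ meeting $\partial N\oplus Q$ oddly, define $y_S$ as the measure of the set of $t<0$ for which $S$ is a component of $G_t$. These sets form a laminar family, which is computed by sorting and union–find. The width is at most $\max_v(-\pi(v))\le\lambda$. Also

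$$y(uv)\le\big(h(uv)-\pi(u)\big)+\big(h(uv)-\pi(v)\big)=|\bar c(uv)|.$$

It remains to bound $\sum_Sy_S$.

*Step 1: the negative edges.* Call a component of $G_t$ *rooted* if it is joined to $s$ in the level graph. Let $\alpha_t$ be the number of unrooted components. By Lemma 5, $\alpha_t$ is the number of open ends.

For $uv\in N$, both $\pi(u)$ and $\pi(v)$ are at most $-|\bar c(uv)|$, so $h(uv)<0$. Its two ends are open for a total time $|\bar c(uv)|$. Therefore

$$\int_{t<0}\alpha_t\,dt=|\bar c|(N).$$

Consider a component $S$ of $G_t$. A negative edge leaving $S$ contributes one open end to $S$, and a negative edge inside $S$ contributes zero or two. So $|S\cap\partial N|$ is odd exactly when $S$ is unrooted.

Let $\beta_t$ be the number of components that meet $Q_t$ oddly. All of these are rooted, so exactly $\alpha_t+\beta_t$ components meet $\partial N\oplus Q_t$ oddly. Replacing $Q_t$ by $Q$ changes the parity of at most one component for each $q$ with $\pi(q)\le t<\theta_q$. Integrating over $t<0$ gives

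$$\sum_Sy_S\ \ge\ |\bar c|(N)+\int_{t<0}\beta_t\,dt-\sum_q\big(\theta_q-\pi(q)\big).\tag{5}$$

*Step 2: comparison with the odd sets in $\Gamma$.* For $t<0$, write $q\sim_tq'$ if $q=q'$ or $z(q,q')\ge-2t$. By laminarity this is an equivalence relation. Each class is a singleton or a set $B$ of the family, so it has odd size. A nonsingleton $B$ is a class for a set of $t$ of measure $z_B/2$. Hence

$$\int_{t<0}\ \sum_{\text{classes }C}(|C|-1)\,dt=Z.\tag{6}$$

We claim that, for $t<-2\mu$, all vertices of $Q_t$ in one component of $G_t$ are equivalent.

Let $v$ be a vertex of $G_t$. Since $\pi(v)<-2\mu$, inequality (2) implies that $\pi(v)=o_q+d(q,v)$ for some $q\in Q$. Call this vertex $\sigma(v)$. Then $d(q,v)<Y_q\le r_q$, so $\sigma(v)\in R(v)$.

Suppose $uv$ is an edge of $G_t$, and $q=\sigma(u)$ differs from $q'=\sigma(v)$. The corresponding edge of the first kind in $\Gamma$, together with (3), gives

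$$2t\ge2h(uv)=o_q+o_{q'}+\ell(qq')\ge-z(q,q').$$

Thus $\sigma(u)\sim_t\sigma(v)$ along every edge of $G_t$.

Suppose $q\in Q_t$, and $q'=\sigma(q)$ differs from $q$. The corresponding edge of the second kind gives

$$2t\ge2\theta_q=o_q+o_{q'}+d(q',q)\ge-z(q,q').$$

Thus $q\sim_t\sigma(q)$ for every $q\in Q_t$. This proves the claim.

*Step 3: counting.* Let $t<-2\mu$. By the claim, a class contained in $Q_t$ is a disjoint union of sets $S\cap Q_t$, where $S$ ranges over some components of $G_t$. The class is odd, so one of these sets is odd. Therefore

$$\beta_t\ \ge\ \#\{\text{classes contained in }Q_t\}\ \ge\ |Q_t|-\sum_C(|C|-1).$$

Integrating over $t<-2\mu$ and using (6),

$$\int_{t<0}\beta_t\,dt\ \ge\ \sum_q(-2\mu-\theta_q)-Z.$$

Substitute this into (5). Since $-2\mu-2\theta_q+\pi(q)=-2\mu-o_q=Y_q-4\mu$, the lemma follows. ∎

We record the resulting duality gap. For any $P\subseteq E$, put $J=N\oplus P$ and $Q_P=Q\oplus\partial P$. By (1), (4), Lemma 8 and the width bound,

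$$\begin{aligned}\bar c(P)+\lambda|Q_P|-C_\lambda(M)+5\eta\ &\ge\ |\bar c|(J)+\lambda|Q_P|-\sum_Sy_S\\ &\ge\ \sum_{e\in J}\big(|\bar c(e)|-y(e)\big)+\sum_Sy_S\big(|\delta(S)\cap J|+|S\cap Q_P|-1\big).\end{aligned}\tag{7}$$

Because $\partial J\oplus Q_P=\partial N\oplus Q$, the number $|\delta(S)\cap J|+|S\cap Q_P|$ is odd for every $S$ in the family. So every term in the last line is nonnegative.

Take $\lambda=K\mu$ and let $P$ attain $\Phi$. Since $\bar c(P)\le c(P)+\eta$, we get

$$C^*(K\mu)\le\Phi+6\eta.\tag{8}$$

Thus sparsification raises the optimum by only $O(\eta)$.

### 3.4 Choosing the next scale

Let $\lambda_j=2^j\mu$. For $j=L+1,\dots,2L$, run Section 3.2 with $\lambda=\lambda_j$ to get a matching $M_j$. Let $U_j$ be the set of its unmatched vertices with $r_q\ge\lambda_j$. Halving $\lambda_j$ saves $\lambda_j/2$ at each of these vertices and increases no other penalty. So by (4),

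$$C^*(\lambda_{j-1})\le C^*(\lambda_j)+\eta/L-\lambda_j|U_j|/2.$$

Sum over $j$, and use (8) and $C^*\ge-2\eta$. This gives $\sum_j\lambda_j|U_j|\le2\Phi+18\eta$.

Choose $j$ to minimize $\lambda_j|U_j|$. From now on write $\lambda,M,U$ for $\lambda_j,M_j,U_j$, and let $y$ be the corresponding moat system from Lemma 8. Then

$$\lambda|U|\le(2\Phi+18\eta)/L.\tag{9}$$

### 3.5 Lifting the matching

The paths represented by $M$ may share negative edges, so their symmetric difference can cost much more than their sum. The next lemma limits the loss to $O(\mu)$ per path.

**Lemma 9.** Given simple paths $P_1,\dots,P_k$, one can find a set $F$ with $\partial F=\bigoplus_i\partial P_i$ and

$$\bar c(F)\le\sum_i\bar c(P_i)+12k\mu,$$

in time near-linear in the total size of the paths.

*Proof.* We grow a forest $\Psi$. It starts with the at most $2k$ path endpoints as isolated vertices. To process $P_i$, cut it into pieces at all vertices already in $\Psi$. Take the pieces in order. Add a piece to $\Psi$ if its ends lie in different components, and discard it otherwise.

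Each added piece merges two components, so at most $2k$ pieces are ever added. The discarded pieces therefore form at most $3k$ maximal subpaths. Each costs at least $-2\mu$ by (2). Hence $\bar c(\Psi)\le\sum_i\bar c(P_i)+6k\mu$.

The two ends of each $P_i$ are connected in $\Psi$. So $\Psi$ contains a set $F$ with the required odd-degree vertices, found by a pass from the leaves. We have $|\partial\Psi|\le4k$ and $|\partial F|\le2k$. By (2), $\bar c(\Psi\setminus F)\ge-6k\mu$, which gives the bound. ∎

Each edge of $M$ represents one or three paths in $G$, of total cost at most its length. For every unmatched $q\notin U$, take also a path of cost $r_q$ from $q$ to $A$. There are at most $3|Q|/2$ paths. Each is a single edge or a shortest path of cost below $K\mu$, so all of them can be listed in $\tilde O(Kn)$ time.

Apply Lemma 9 to obtain $F$, and put $Q'=Q\oplus\partial F$. Then $Q'\subseteq U\cup A$. Since $\lambda|A|\le\eta/L$, inequality (9) proves part (b) of Proposition 6.

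The paths cost at most $C_\lambda(M)-\lambda|U|$ in total. Therefore

$$\bar c(F)+\lambda|Q'|\le C_\lambda(M)+19\eta.\tag{10}$$

### 3.6 The new certificate

Put $J=N\oplus F$. By (10), the last line of (7) with $P=F$ is at most $24\eta$.

Obtain $y'$ from $y$ by deleting every set $S$ with $|\delta(S)\cap J|\ge2$. Define

$$c'(e)=-y'(e)\ \text{ for }e\in J,\qquad c'(e)=|\bar c(e)|\ \text{ for }e\notin J.$$

Then $y'$ is a certificate for $c'$ of width at most $\lambda$.

The function $\bar c^F$ equals $-|\bar c|$ on $J$ and $|\bar c|$ elsewhere. Using $k\le2(k-1)$ for $k\ge2$, we get

$$\|c'-\bar c^F\|_1=\sum_{e\in J}\big(|\bar c(e)|-y(e)\big)+\sum_{S\text{ deleted}}y_S\,|\delta(S)\cap J|\le48\eta.$$

Finally, $\|\bar c^F-c^F\|_1\le\eta$. This proves part (a) and completes the proof of Proposition 6. ∎

## 4. Proof of Theorem 1

**Rounding.** Let $\beta\ge0$ be the least value such that the edges of weight at most $\beta$ contain a $T$-join. It is found by sorting and union–find, and $\beta\le\mathrm{OPT}\le n\beta$. If $\beta=0$, return a join of zero-weight edges.

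Otherwise delete the edges heavier than $n\beta$, and round the other weights up to multiples of $\varepsilon\beta/(3n)$. Some optimal join is a forest, so this loses a factor of at most $1+\varepsilon/3$. After rescaling, the weights are integers of size $O(n^2/\varepsilon)$ and $\mathrm{OPT}\ge1$.

**Algorithm.** Set $L=\lceil1046/\varepsilon\rceil$. Start with $J_0=\emptyset$, $c_0=w$, the empty certificate, and a power of two $\mu_0\in[\frac1{2nL},\frac1{nL}]$.

While $Q_i=T\oplus\partial J_i$ is nonempty, apply Proposition 6 to $(c_i,\mu_i,Q_i)$ and set

$$J_{i+1}=J_i\oplus F,\qquad c_{i+1}=c',\qquad\mu_{i+1}=\lambda.$$

When $Q_i=\emptyset$, return $J_i$.

**Total loss.** Define $\eta_i=\mu_i|Q_i|$, $w_i=c_i^{J_i}$ and $g_i=w_i(J_i)$. Then $w_0=w$, and part (a) gives $\|w_{i+1}-w_i\|_1\le50\eta_i$.

By (1), $c_i(J_i\oplus J)=w_i(J)-g_i$ for every $J\subseteq E$. So the value $\Phi_i$ at stage $i$ satisfies

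$$\Phi_i\le w_i(J)-g_i+K\mu_i\,|T\oplus\partial J|\qquad\text{for all }J\subseteq E.\tag{11}$$

Suppose $k\ge1$ stages have been completed, and put $\mathcal E=\sum_{i=0}^k\eta_i$. Let $J^*$ be an optimal $T$-join.

For $i\le k-2$, use $J=J_{i+2}$ in (11). Since $\mu_{i+2}\ge K\mu_i$,

$$\Phi_i\le g_{i+2}-g_i+\eta_{i+2}+50(\eta_i+\eta_{i+1}).$$

For $i=k-1$, use $J=J^*$ to get $\Phi_{k-1}\le\mathrm{OPT}+50\mathcal E-g_{k-1}$. Summing, and using $g_0=0$,

$$\sum_{i<k}\Phi_i\le g_k-g_1+\mathrm{OPT}+151\mathcal E.$$

Since $w\ge0$, we have $g_1\ge-50\mathcal E$. Lemma 3, applied to $c_k$ and $J_k\oplus J^*$, gives

$$g_k\le w_k(J^*)+\eta_k\le\mathrm{OPT}+51\mathcal E.\tag{12}$$

Thus $\sum_{i<k}\Phi_i\le2\,\mathrm{OPT}+252\mathcal E$. Summing part (b) over the stages now yields

$$\mathcal E-\eta_0\le(4\,\mathrm{OPT}+523\,\mathcal E)/L.$$

Because $\eta_0\le\mathrm{OPT}/L$ and $L\ge1046$, we conclude that

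$$\mathcal E\le10\,\mathrm{OPT}/L.\tag{13}$$

**Termination and ratio.** If $Q_k\ne\emptyset$, then (13) gives $\mu_k\le\eta_k\le\mathrm{OPT}$. The scale at least doubles in each stage, so there are $O(\log(n/\varepsilon))$ stages.

At termination $\eta_k=0$, so (12) gives $w_k(J_k)\le w_k(J^*)$. Hence

$$w(J_k)\le\mathrm{OPT}+\|w_k-w\|_1\le\mathrm{OPT}+50\mathcal E\le(1+\varepsilon/2)\mathrm{OPT}.$$

Including the rounding, the ratio is at most $(1+\varepsilon/2)(1+\varepsilon/3)\le1+\varepsilon$.

**Running time.** Run Fact A with its accuracy rounded down to a power of two and with a dyadic rescaling factor. Then all numbers are dyadic, and each stage adds $O(L+\log n)$ bits. Bit lengths are therefore polynomial in $L$ and $\log n$. Since $K=2^{O(1/\varepsilon)}$, the total time is $2^{O(1/\varepsilon)}m\log^{O(1)}m$. A union bound over the stages gives the success probability. ∎

## 5. Proof of Lemma 4

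Edmonds' weighted search computes shortest paths under conservative costs, provided it starts from a dual solution whose sets are blossoms. The sets in our certificates need not be blossoms. We overcome this by divide and conquer on the laminar family.

### 5.1 Matching background

Let $H$ have edge costs $\omega$. A *dual* consists of vertex values $x$ and values $z\ge0$ on a laminar family of odd sets, with

$$x_a+x_b-z(a,b)\le\omega(ab)\quad\text{for every edge }ab.$$

If the whole vertex set belongs to the family, its $z$-value may have either sign. The dual is *structured* for a matching $M$ if the edges of $M$ are tight and the family is given as nested Edmonds blossoms for $M$, built from tight edges. Edmonds' algorithm [Edm] produces a minimum-cost perfect matching with a structured dual.

**Fact C (one weighted search; [Edm, GMG], see also [CGS]).** Suppose a perfect matching $M$ of $H$ is given with a structured dual. Add a vertex $s$ adjacent to all vertices, with arbitrary costs. One search from $s$ takes near-linear time and produces a structured dual for $M$ in $H+s$ in which the whole vertex set is a blossom.

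For every vertex $a$, this blossom yields a perfect matching $M_a$ of $H+s-a$. It consists of tight edges and has $(|B|-1)/2$ edges inside each blossom $B$. It therefore has minimum cost, and

$$\omega(M_a)-\omega(M)=x_s-x_a.\tag{14}$$

The set $M_a\oplus M$ is an alternating path from $a$ to $s$. The usual recursive expansion lists it in logarithmic time per edge, using lowest common ancestors in the blossom tree to skip levels that contribute no edge.

### 5.2 Changing the offsets

For conservative costs and offsets $o$, write $\pi_o(v)=\min_u(o(u)+d(u,v))$.

**Lemma 10.** In any graph with conservative costs, given $o$ and $\pi_o$, one can compute $\pi_{o'}$ for any other offsets $o'$ in near-linear time.

*Proof.* Splitting vertices into paths of zero-cost edges preserves distances, so assume the maximum degree is 3. Let $N$ be the set of negative edges.

*The gadget.* Build $H$ as follows. Replace each vertex $v$ by a zero-cost clique $C_v$, of size 5 if $v\in\partial N$ and of size 6 otherwise. Replace each edge $uv$ by a complete bipartite graph between $C_u$ and $C_v$, with all costs $|c(uv)|$. Join $s$ to every node of $C_u$ at cost $o(u)$.

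In a perfect matching of $H$, the original edges used an odd number of times form a set $J$ with $\partial J=\partial N$. Conversely, each such $J$ lifts to a perfect matching of cost $|c|(J)$. By (1), a lift $M$ of $N$ is a minimum-cost perfect matching of $H$.

Similarly, let $a\in C_v$. A perfect matching of $H+s-a$ that matches $s$ into $C_u$ projects to a set $J$ with $\partial J=\partial N\oplus\{u\}\oplus\{v\}$. Each such $J$ lifts, because every clique retains at least three nodes. By (1), the minimum cost of a perfect matching of $H+s-a$ is

$$|c|(N)+\pi_o(v).\tag{15}$$

*Recovering a dual.* We use the observation of [CGS] that these values determine the blossoms. By Edmonds' algorithm and Fact C, there exists a structured dual on $H+s$, for some minimum-cost perfect matching of $H$, in which the whole vertex set is a blossom. Shift $x$ so that $x_s=0$, compensating in the top $z$-value. Then (14) and (15) give $x_a=-\pi_o(v)$ for $a\in C_v$. So $x$ is known.

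Put $\xi(ab)=x_a+x_b-\omega(ab)$. We have $\xi(ab)\le z(a,b)$, with equality on blossom edges, and each blossom is connected by its blossom edges. Hence the nontrivial components of $\{ab:\xi(ab)\ge t\}$ are exactly the maximal blossoms $B$ with $\sum_{B'\supseteq B}z_{B'}\ge t$. Kruskal's algorithm therefore recovers the top blossom, all blossoms with $z_B>0$, and their values.

By complementary slackness, $M$ is tight and has $(|B|-1)/2$ edges inside each recovered set $B$. Within $B$, contract the maximal recovered proper subsets and keep only the tight edges. The resulting graph is factor-critical, since it is spanned by the nested odd cycles of the dual above. Also, $M$ induces a near-perfect matching on it. One unweighted Edmonds search thus shrinks it to a single blossom.

These graphs are edge-disjoint. In near-linear total time we obtain a structured dual for $M$ in $H+s$.

*Replacing $s$.* For every blossom $B$ containing $s$, subtract $z_B/2$ from $x$ on $B$ and discard $B$, as in the liquidation step of [DPS]. Constraints inside $B$ do not change, and edges leaving $B$ gain slack. No edge of $M$ leaves $B$, because $s$ is its base. No edge of a surviving blossom leaves $B$, by laminarity.

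Deleting $s$ therefore leaves a structured dual for $M$ in $H$. Attach a new $s$ using the offsets $o'$, apply Fact C, and read off $\pi_{o'}$ from (14) and (15). ∎

### 5.3 Divide and conquer

View the laminar family of a certificate as a rooted tree $\mathcal T$, in which the edge above $S$ has length $y_S$. Let $\varphi(v)$ be the smallest set containing $v$, or the root if there is none. The certificate conditions become:

- $|c(uv)|\ge\operatorname{dist}_{\mathcal T}(\varphi(u),\varphi(v))$, with equality on negative edges;
- the tree paths of the negative edges are edge-disjoint.

Call any such pair $(\mathcal T,\varphi)$ an *embedding*. Conversely, an embedding yields a certificate, so embedded costs are conservative.

**Lemma 11.** Given an embedded graph and offsets $o$, one can compute $\pi_o$ in time near-linear in the size of the graph and the tree.

*Proof.* If $\mathcal T$ has at most one edge, there is at most one negative edge, and a constant number of runs of Dijkstra's algorithm suffice.

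Otherwise let $p$ be a centroid of $\mathcal T$. A *branch* is a component of $\mathcal T-p$ together with its edge to $p$. We also count $\{p\}$ as a branch. Assign the vertices with $\varphi(v)=p$ to this last branch, and every other vertex to the branch containing its image.

Form a graph $G^\circ$ by adding a set $X$ of new vertices, all mapped to $p$:

- Subdivide each edge $uv$ whose ends belong to different branches. Give the half at $u$ the absolute cost $\operatorname{dist}_{\mathcal T}(\varphi(u),p)$ and the sign of $c(uv)$. Give the other half the remaining cost.
- Attach to each vertex $v$ a new pendant vertex by an edge of cost $\operatorname{dist}_{\mathcal T}(\varphi(v),p)$.

Distances between old vertices do not change. Let $G^\circ/X$ be obtained by identifying $X$ to one vertex $a$, the *apex*. Both $G^\circ$ and $G^\circ/X$ are embedded in $\mathcal T$, so both are conservative. We have

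$$d_{G^\circ/X}(a,v)=\min_{u\in X}d_{G^\circ}(u,v).\tag{16}$$

Indeed, a simple path from $a$ lifts to a path from $X$. Conversely, a path from $X$ to $v$ projects to an edge set with odd-degree vertices $\{a\}\oplus\{v\}$. For $v\in X$, both sides are zero.

The graph $G^\circ/X$ splits at $a$ into one graph per branch, embedded in that branch. In each of them, keep only the cheapest of any parallel edges, and recursively compute the distances from $a$. By (16), this gives $\pi$ on $G^\circ$ for the offsets that are zero on $X$ and huge elsewhere. Apply Lemma 10 to switch to the offsets $o$ on the old vertices and huge offsets on $X$.

Let $k$ be the size of the original input. The recursion has depth $O(\log k)$, with $O(k)$ subproblems at each depth. Each subproblem contains $O(\log k)$ apexes. One with $n'$ original vertices and $m'$ original edges therefore has size $O(m'+(n'+\log k)\log k)$. At each depth, every original vertex or edge lies in at most one subproblem. The total time is $\tilde O(k)$. ∎

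### 5.4 Completing the proof

Replace each edge $e$ of $G$ by a path of three edges with costs $\tau/2,\ c(e),\ \tau/2$. Map each new vertex to the same tree node as its original neighbor, and give it a huge offset. This is an embedding, and the distances between original vertices are those of $c+\tau$. Lemma 11 computes $\pi$.

To obtain $\sigma$, scale all numbers to integers and append the index of $u$ to $o(u)$ as additional low-order bits. These bits of $\pi(v)$ identify the first minimizer.

To list a path to $v$, use the last search performed in Lemma 10. Choose $a\in C_v$ and list $M_a\oplus M$. The edges used an odd number of times form a set $P$ with $\partial P=\{\sigma(v)\}\oplus\{v\}$ and cost $d(\sigma(v),v)$. Any simple $\sigma(v)$–$v$ path in $P$ is shortest, since the rest of $P$ is a union of cycles.

It remains to bound the length of $M_a\oplus M$. The set $P$ consists of some number $k$ of complete three-edge paths. By Lemma 3,

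$$k\tau-2\mu\le d(\sigma(v),v).$$

The matching $M$ uses no copy of a positive edge. The matching $M_a$ uses at most one copy of each, since otherwise lifting its projection would be cheaper. So the alternating path uses $O(k)$ copies of positive edges.

The nonpositive edges of the subdivided graph form a matching. The alternating path therefore visits only $O(k+1)$ cliques, each of constant size. This gives the listing time in Lemma 4. ∎
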